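\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{repsalem}{Theorem \ref{theoremsalem}}
\newtheorem*{reppartial}{Theorem \ref{theorempartial}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\FD}{FD}

\begin{document}
\title{Salem sets of continued fractions with restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

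\begin{abstract}
For $I\subset\N$, let $J_I$ be the set of irrationals in $[0,1]$ all of whose continued fraction digits belong to $I$. We prove that for every sufficiently small $\delta>0$ there is an infinite set $I$ such that $J_I$ is a Salem set of dimension $\delta$, that is, its Fourier and Hausdorff dimensions both equal $\delta$. The digits can be required to be primes, or squares. The set $I$ is chosen at random. The main ingredient is a deterministic bound for exponential sums over continued fractions in which a large part of the digits is prescribed arbitrarily. We obtain it from a differencing argument that lowers the frequency of such a sum until the discretized sum-product theorem applies.
\end{abstract}
\maketitle

\section{Introduction}\label{sectionintroduction}

\begin{definition}
The \emph{Fourier dimension} $\FD(X)$ of a Borel set $X\subset\R$ is the supremum of the numbers $t\in[0,1]$ for which some probability measure $\mu$ with $\mu(X)=1$ satisfies
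\[
\widehat\mu(\xi):=\int e^{-2\pi i\xi x}\,d\mu(x)=O(|\xi|^{-t/2}).
\]
It never exceeds the Hausdorff dimension $\HD(X)$ (see \cite{Mattila}), and $X$ is a \emph{Salem set} when the two agree. The following facts are classical:
\begin{itemize}
\item Random constructions give Salem sets of every dimension in $(0,1)$ \cite{Salem}.
\item For $\tau>2$, the numbers with irrationality exponent at least $\tau$ form a Salem set \cite{Kaufman2}. (For recent deterministic examples of another kind, see \cite{LSX}.)
\item A set of positive Fourier dimension contains numbers that are normal in every base \cite{DEL}. Hence forbidding a digit in an integer base always produces a set of Fourier dimension zero.
\end{itemize}
\end{definition}

{\bf Convention.} We write $e(x)=e^{2\pi ix}$. Logarithms are to base $2$, $|U|$ is the Lebesgue measure of $U\subset\R$, and $\DD$ is the open unit disc in $\C$.

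\subsection{A question about restricted digits}
For $I\subset\N$ put
\[
J_I=\{[0;a_1,a_2,\ldots]:a_n\in I\text{ for all }n\}.
\]
These sets behave quite differently from their analogues in integer bases. R. Kaufman \cite{Kaufman1} showed that $\FD(J_I)>0$ for $I=\{1,\ldots,N\}$ with $N\geq3$. M. Queff\'elec and O. Ramar\'e \cite{QR} extended this to finite sets $I$ with $\HD(J_I)>1/2$, and T. Jordan and T. Sahlsten \cite{JS} treated Gibbs measures of dimension greater than $1/2$. The threshold $1/2$ was removed by the sum-product method of J. Bourgain and S. Dyatlov \cite{BD}: by work of T. Sahlsten and C. Stevens \cite{SS}, one has $\FD(J_I)>0$ whenever $\#I\geq2$.

All of these are lower bounds that fall well short of the Hausdorff dimension. To our knowledge, the literature determines $\FD(J_I)$ only in the trivial cases $\#I\leq1$ and $I=\N$, and it leaves the following open.

\begin{question}\label{questionsalem}
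Can $J_I$ be a Salem set of dimension strictly between $0$ and $1$?
\end{question}

We show that it can, and that the digits may be drawn from any set which is not too sparse.

\begin{definition}
Let $0<\theta\leq1$. A set $D\subset\N$ is \emph{$\theta$-dense} if $\#(D\cap[2^\ell,2^{\ell+1}))\geq2^{\theta\ell}$ for all sufficiently large integers $\ell$.
\end{definition}

\begin{repsalem}
For every $0<\theta\leq1$ there exists $\delta_0>0$ with the following property. Let $D\subset\N$ be $\theta$-dense, let $0<\delta\leq\delta_0$, and let $E\subset\N$ be a possibly empty set with $\HD(J_E)<\delta$. Then there is a set $I$ with $E\subset I\subset E\cup D$ such that
\[
\FD(J_I)=\HD(J_I)=\delta.
\]
Moreover, there is a probability measure $\mu$, carried by numbers whose digits increase strictly and lie in $I\cap D$, such that $\widehat\mu(\xi)=O_\varepsilon(|\xi|^{-\delta/2+\varepsilon})$ for every $\varepsilon>0$.
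\end{repsalem}

\begin{corollary}
The answer to Question \ref{questionsalem} is affirmative. Every sufficiently small dimension occurs, even if $I$ is required to consist of primes, or of squares.
\end{corollary}
\begin{proof}
The primes and the squares are both $1/3$-dense. Take $E=\emptyset$.
\end{proof}

The closure of $J_I$ differs from $J_I$ by a set of rationals, so these examples also give compact Salem sets that are mapped into themselves by the Gauss map. A second consequence concerns the numbers whose digits tend to infinity. I. J. Good \cite{Good} proved that they form a set of Hausdorff dimension exactly $1/2$, and this set carries no invariant probability measure.

\begin{corollary}
If $D$ is $\theta$-dense for some $\theta>0$, then the numbers whose digits increase strictly and lie in $D$ form a set of positive Fourier dimension. In particular, some of them are normal in every base.
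\end{corollary}
\begin{proof}
Use the measure $\mu$ of Theorem \ref{theoremsalem}, together with \cite{DEL}.
\end{proof}

\begin{remark}
Our $\delta_0$ is very small and we do not compute it. The proof needs $I$ to be infinite. It does not decide whether $J_I$ can be a Salem set for finite $I$, or whether the badly approximable numbers form a Salem set.
\end{remark}

\subsection{Exponential sums with prescribed digits}
To construct $I$ we add to $E$ a random sample from each of the sets
\[
D_n=D\cap[2^{\ell_n},2^{\ell_n+1}),\qquad \ell_n=n+n_0,
\]
where $n_0$ is a large constant. Under $\mu$, the $n$th digit is drawn from the $n$th sample. Alphabets assembled from finite blocks of ever larger digits, with the dimension controlled through the pressure, were used by L. Fishman, D. Simmons, and M. Urba\'nski \cite{FSU}, and we control $\HD(J_I)$ in the same manner.

The difficulty is the Fourier decay. Salem's argument \cite{Salem} rests on a product formula for $\widehat\mu$, which is not available here. The martingale constructions of \cite{LP, ShS} make an independent choice inside each cylinder, whereas we must use the same digits in all cylinders. We use instead a moment inequality for multilinear averages, of the type found in \cite{GLZ}. It leads to sums in which the digits indexed by a set $B$ are averaged, those indexed by a set $S$ are averaged in mean square, and those indexed by a set $T$ take the worst possible values. Give the index $n$ the weight $2\ell_n$, and write $|B|$ for the total weight of $B$. What we need is the following.

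\begin{reppartial}[Abridged]
Partition $\{1,\ldots,M\}$ into sets $B,S,T$ of total weight $L$, and let $\log|\xi|$ be close to $L$. If $|B|\geq\max(|T|,\varepsilon L)$ and $M$ is large, then for every choice of the digits indexed by $T$,
\[
\EE_S\big|\EE_B\,e(\xi[0;a_1,\ldots,a_M])\big|^2\leq2^{-\delta_0|B|}.
\]
Here $\delta_0>0$ depends only on $\theta$.
\end{reppartial}

This does not follow from the usual arguments for Fourier decay. For example, suppose that $S$ is empty and $T$ is the final half of the indices by weight. We are then summing over continued fractions with denominators of size about $q$ at a frequency of size about $q^4$, while the method of \cite{BD} works at frequencies up to about $q^2$. We close this gap with a form of Weyl differencing (Lemma \ref{lemmadifferencing}). As in the Tarry--Escott problem, the pigeonhole principle supplies signed sums of phases in which many Taylor coefficients nearly cancel. The poles of the M\"obius maps involved are distinct, and this prevents the cancellation from being too strong.

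Section \ref{sectionwords} sets up the notation and collects elementary estimates. Section \ref{sectiontwolemmas} contains the differencing lemma and the application of the sum-product theorem. Theorem \ref{theorempartial} is proved in Section \ref{sectionpartial}, and Theorem \ref{theoremsalem} in Section \ref{sectionsalem}.

Sections \ref{sectiontwolemmas} and \ref{sectionpartial} each rely on the preceding ones. Section \ref{sectionsalem} uses only the notation of Section \ref{sectionwords} and the statement of Theorem \ref{theorempartial}.

\section{Words, good positions, and phases}\label{sectionwords}

Fix a $\theta$-dense set $D$, and an integer $n_0\geq7$ so large that the sets $D_n$ above satisfy $\#D_n\geq2^{\theta\ell_n}$ for all $n\geq1$. Let $P_0=0$ and $P_n=2(\ell_1+\cdots+\ell_n)$. We identify the index $n$ with the interval $(P_{n-1},P_n]$, so that the weight of a set of indices is its Lebesgue measure.

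Throughout Sections \ref{sectionwords}--\ref{sectionpartial}, $M$ is a large integer and $L=P_M$. Thus $M$ and $\ell_M$ are $O(\sqrt L)$. We also fix a set $T\subset\{1,\ldots,M\}$, a prescribed digit in $D_n$ for each $n\in T$, and a point $z_*\in[0,1/2]$. All estimates are uniform in these three choices.

{\bf Convention.} $A\lesssim A'$ means that $A\leq2^{C\sqrt L}A'$, where $C$ depends only on $\theta$ and $n_0$, and $A\approx A'$ means $A\lesssim A'\lesssim A$. A statement involving a parameter $\varepsilon>0$ is asserted for all $M$ that are large in terms of $\theta$, $n_0$ and $\varepsilon$. The exponents $\alpha,c,c_1,c_2,\delta_0$ depend on $\theta$ alone.

\subsection{Words}
Let $g_a(z)=1/(a+z)$. For a word $w=b_1\cdots b_j$ let $g_w=g_{b_1}\circ\cdots\circ g_{b_j}$, and let $\overline w=b_j\cdots b_1$. If $q_w$ is the denominator of $g_w(0)$ and $y_w=g_{\overline w}(0)$, then
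\begin{equation}\label{mobius}
g_w(z)=g_w(0)+\frac{(-1)^j}{q_w^2}\cdot\frac{z}{1+y_wz},\qquad g_w'(z)=\frac{(-1)^j}{q_w^2(1+y_wz)^2}\cdot
\end{equation}
Note that $y_{uw}=g_{\overline w}(y_u)$.

For $0\leq t\leq t'\leq L$, let $\WW(t,t')$ be the set of words $(a_n)$, indexed by those $n$ with $t\leq P_{n-1}<t'$, such that $a_n\in D_n$ for every $n$ and $a_n$ is the prescribed digit when $n\in T$. Random words are always uniformly distributed. Since all digits exceed $200$, a nonempty word of this kind satisfies $y_w\leq1/100$, and $|g_w|\leq1/100$ on $\DD$.

\begin{lemma}\label{lemmawords}
Let $0\leq t\leq t'\leq L$.
\begin{itemize}
\item[(a)] If $w\in\WW(t,t')$, then $q_w^2\approx2^{t'-t}$.
\item[(b)] If $w,w'\in\WW(t,t')$ are distinct and $z,z'\in[0,1/2]$, then $|g_w(z)-g_{w'}(z')|\gtrsim2^{-(t'-t)}$. The same is true of the reversed words.
\item[(c)] $\#\WW(t,t')\gtrsim2^{\theta|[t,t']\setminus T|/2}$.
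\end{itemize}
\end{lemma}
\begin{proof}
The indices involved have total weight $t'-t+O(\sqrt L)$. Part (a) follows from $\prod a_n\leq q_w\leq\prod(a_n+1)$, and part (c) from $\#D_n\geq2^{\theta\ell_n}$. For (b), let $a\neq a'$ be the first letters at which the words differ. For $x,x'\in[0,1/2]$ we have
\[
|g_a(x)-g_{a'}(x')|\geq\frac1{2(a+1)(a'+1)},
\]
and each earlier letter $b$ multiplies distances by at least $(b+1)^{-2}$.
\end{proof}

\subsection{Good positions}
\begin{definition}
A point $p\in[0,L]$ is \emph{good} if $|U\setminus T|\geq|U|/100$ for every interval $U$ with $p\in U\subset[0,L]$. The good points form a compact set $\GG$.
\end{definition}

Put $\alpha=\theta/200$.

\begin{lemma}\label{lemmagood}
\leavevmode
\begin{itemize}
\item[(a)] $|[0,L]\setminus(T\cup\GG)|\leq|T|/40$.
\item[(b)] Let $p\in\GG$, $0\leq r\leq\lambda$, $z\in[0,1/2]$ and $a\in\C$. If $p+\lambda\leq L$ and $w\in\WW(p,p+\lambda)$ is random, then
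\[
\PP(|g_w(z)-a|\leq2^{-r})\lesssim2^{-\alpha r}.
\]
If $\lambda\leq p$ and $w\in\WW(p-\lambda,p)$ is random, then the same bound holds for $g_{\overline w}(z)$.
\end{itemize}
\end{lemma}
\begin{proof}
A compact subset of $[0,L]\setminus\GG$ is covered by finitely many intervals $U$ with $|U\setminus T|\leq|U\cap T|/99$. In a minimal subcover no point lies in three of them. This gives (a), since $2/99<1/40$.

For (b), consider the prefix of $w$ that lies in $\WW(p,p+r)$. By Lemma \ref{lemmawords}(b), the number of prefixes compatible with the event is $\lesssim1$. By Lemma \ref{lemmawords}(c), each has probability $\lesssim2^{-\alpha r}$. The reversed case is identical.
\end{proof}

\subsection{Phases}
For $0\leq t\leq L$, let $x_t=g_w(z_*)$, where $w\in\WW(t,L)$ is random.

\begin{definition}
A \emph{phase} is a holomorphic function on $\DD$ which is real on $(-1,1)$. A phase $\phi$ is \emph{regular} if $\phi'(0)\neq0$ and $|\phi'/\phi'(0)-1|\leq1/2$ on $\DD$. Its \emph{reach at $t$} is $t+\log|\phi'(0)|$. For an interval $U$ we put
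\[
\beta(t;U)=\sup\big\{|\EE\,e(\phi(x_t))|:\phi\text{ is regular and its reach at $t$ lies in }U\big\}.
\]
\end{definition}

Informally, the reach is the position beyond which the digits of $x_t$ no longer affect $e(\phi(x_t))$. The next lemma reduces nearly polynomial phases to regular ones. We write $\|\cdot\|$ for the supremum norm on $\DD$.

\begin{lemma}\label{lemmaregular}
Let $K\geq1$ be an integer depending only on $\theta$. Let $W\geq\varepsilon L$, and let $p\in\GG$ with $p+W\leq L$. Suppose that $\psi$ is a phase with
\[
\|\psi'-Qh\|\leq2^{-W}\|Q\|,
\]
where $Q\neq0$ is a polynomial of degree at most $K$, and $h$ is holomorphic with $2^{-K}\leq|h|\leq2^K$ on $\DD$. Put $\rho=p+\log\|Q\|$. Then
\[
|\EE\,e(\psi(x_p))|\leq2^{-\alpha W/(3K)}+\beta(p+W;[\rho-W,\rho+W]).
\]
\end{lemma}
\begin{proof}
Write $x_p=g_u(x_{p+W})$ with $u\in\WW(p,p+W)$, and let $b=g_u(0)$. By Lemma \ref{lemmagood}(b), outside an event of probability $\lesssim2^{-\alpha W/(2K)}$ the point $b$ is at distance at least $2^{-W/(2K)}$ from every zero of $Q$. Fix such a word $u$. Factoring $Q$ shows that $|Q(b)|\geq3^{-K}2^{-W/2}\|Q\|$.

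The set $g_u(\DD)$ has diameter $\lesssim2^{-W}$. On this set $Q/Q(b)$ and $h/h(b)$ are therefore $1+o(1)$, and so is $\psi'/(Q(b)h(b))$. By \eqref{mobius}, the phase $\psi\circ g_u$ is regular, and
\[
2^{-3W/2}\|Q\|\lesssim|(\psi\circ g_u)'(0)|\lesssim2^{-W}\|Q\|.
\]
Its reach at $p+W$ thus lies in $[\rho-W,\rho+W]$. Averaging over $u$ gives the lemma.
\end{proof}

\section{Two lemmas on exponential sums}\label{sectiontwolemmas}

\subsection{Lowering the reach}
Set
\[
R=10^4,\qquad s=\lceil2(R^2+1)/\theta\rceil,\qquad K=400s+2.
\]
The following lemma uses up digits of weight about $300W$, and in return lowers the reach by a much larger multiple of $W$. It also bounds the loss of reach from above, which will keep us from overshooting.

\begin{lemma}\label{lemmadifferencing}
Let $W\geq\varepsilon L$ and $t\geq0$, and let $p\in\GG$ satisfy $t+300W\leq p\leq L-W$. If $\phi$ is a regular phase whose reach at $t$ is $\rho$, then
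\[
|\EE\,e(\phi(x_t))|^{2s}\leq2^{-\alpha W/(4K)}+\beta\big(p+W;[\rho-KW,\rho-(R-2)W]\big).
\]
\end{lemma}
\begin{proof}
Write $x_t=g_{uwv}(x_p)$, where
\[
u\in\WW(t,p-200W),\quad w\in\WW(p-200W,p-W),\quad v\in\WW(p-W,p).
\]
It is enough to prove the bound with $u$ and $v$ fixed. Since $p$ is good, we have $|[p-200W,p-W]\setminus T|\geq W$, so each value of $w$ has probability $\lesssim2^{-\theta W/2}$. Put $Z=2^{\rho-p}$.

\emph{Step 1: Differencing.} For a tuple $\mathbf w=(w_1,\ldots,w_s)$ of values of $w$, let
\[
\Phi_{\mathbf w}=\sum_{j=1}^s\phi\circ g_{uw_j}.
\]
Then $\|\Phi_{\mathbf w}'\|\lesssim2^WZ$. Sort the tuples into classes by rounding the first $R$ Taylor coefficients of $\Phi'_{\mathbf w}$ at $g_v(0)$ down to multiples of $2^{W-RW}Z$. By Cauchy's estimates, the number of classes is $\lesssim2^{R^2W}$.

Choose $\mathbf w$ at random, then choose $\mathbf w'$ at random in the class of $\mathbf w$, and put
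\[
\psi=(\Phi_{\mathbf w}-\Phi_{\mathbf w'})\circ g_v.
\]
For each real $x\in\DD$, the Cauchy--Schwarz inequality over the classes gives
\[
|\EE_w\,e(\phi(g_{uwv}(x)))|^{2s}=|\EE_{\mathbf w}\,e(\Phi_{\mathbf w}(g_v(x)))|^2\leq\EE_{\mathbf w,\mathbf w'}\,e(\psi(x)).
\]
Taking $x=x_p$ and using Jensen's inequality, we obtain
\begin{equation}\label{differenced}
|\EE\,e(\phi(g_{uwv}(x_p)))|^{2s}\leq\EE_{\mathbf w,\mathbf w'}\big|\EE_{x_p}\,e(\psi(x_p))\big|.
\end{equation}
The probability that $\mathbf w'$ is a permutation of $\mathbf w$ is at most $s!$ times the number of classes times the probability of a single tuple. This is $\lesssim2^{R^2W-s\theta W/2}\leq2^{-W}$. From now on we fix a pair for which $\mathbf w'$ is not a permutation of $\mathbf w$.

The set $g_v(\DD)$ has diameter $\lesssim2^{-W}$. By Taylor's formula and the definition of the classes, $|\Phi'_{\mathbf w}-\Phi'_{\mathbf w'}|\lesssim2^{W-RW}Z$ on this set. Hence
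\begin{equation}\label{upper}
\|\psi'\|\lesssim2^{-RW}Z.
\end{equation}

\emph{Step 2: A lower bound.} We claim that
\begin{equation}\label{lower}
\|\psi'\|\gtrsim2^{-400sW}Z.
\end{equation}
After cancellation we have $\psi=\sum_{j=1}^Jm_j\,\phi\circ g_{\omega_j}$, where $1\leq J\leq2s$, the $m_j$ are integers with $1\leq|m_j|\leq s$, and the $\omega_j$ are distinct words of the form $uwv$. In the variable $\zeta=-1/z$, formula \eqref{mobius} reads
\[
g_{\omega_j}(z)=b_j+\frac{\eta_j}{y_j-\zeta},
\]
with $b_j,y_j\in[0,1/100]$ and $|\eta_j|\approx2^{-(p-t)}$. In particular $|\phi'(0)\eta_j|\approx Z$ and $|\eta_j|\lesssim2^{-300W}$. By Lemma \ref{lemmawords}(b), applied to the reversals of the words $wv$, the points $y_j$ are $\Delta$-separated for some $\Delta\approx2^{-200W}$.

Let $\Pi_j=\prod_{l\neq j}|y_j-y_l|$. Number the words so that $\Pi_1$ is the largest of these products, and put $f(\zeta)=\prod_{l\neq1}(\zeta-y_l)$. On the circle $C_j=\{|\zeta-y_j|=\Delta/2\}$ we have
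\[
|f(\zeta)|=\frac{|\zeta-y_j|}{|\zeta-y_1|}\prod_{l\neq j}|\zeta-y_l|\leq2^{2s}\Pi_j\leq2^{2s}\Pi_1
\]
and
\[
\phi\Big(b_j+\frac{\eta_j}{y_j-\zeta}\Big)=\phi(b_j)+\frac{\phi'(b_j)\eta_j}{y_j-\zeta}+O\big(|\phi'(0)|\,\eta_j^2\Delta^{-2}\big).
\]
The left-hand side of the last formula is holomorphic on and outside $C_j$. In the $j$th term of the following integral we may therefore move the contour to $C_j$. Since $f(y_j)=0$ for $j\neq1$, we find that
\[
\left|\frac1{2\pi i}\oint_{|\zeta|=2}\psi(-1/\zeta)f(\zeta)\,d\zeta+m_1\phi'(b_1)\eta_1f(y_1)\right|\lesssim2^{-100W}Z\,\Pi_1.
\]
The second term has modulus $\approx Z\Pi_1$, so the integral has modulus $\gtrsim Z\Pi_1\geq Z\Delta^{2s}$. On the other hand, the integral does not change when $\psi$ is replaced by $\psi-\psi(0)$, so its modulus is $\lesssim\|\psi'\|$. This proves \eqref{lower}.

\emph{Step 3: Return to regular phases.} In the identity $\psi'=\big((\Phi'_{\mathbf w}-\Phi'_{\mathbf w'})\circ g_v\big)\,g_v'$, replace $\Phi'_{\mathbf w}-\Phi'_{\mathbf w'}$ by its Taylor polynomial of degree $K$ at $g_v(0)$. By \eqref{mobius} the result has the form $Qh$, where $\deg Q\leq K$ and $h(z)=(1+y_vz)^{-K-2}$. By \eqref{lower},
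\[
\|\psi'-Qh\|\lesssim2^{-(K+1)W}Z\lesssim2^{-3W}\|\psi'\|.
\]
Thus $\|Q\|\approx\|\psi'\|$, and Lemma \ref{lemmaregular} applies to $\psi$. By \eqref{upper} and \eqref{lower},
\[
\rho-(400s+1)W\leq p+\log\|Q\|\leq\rho-(R-1)W.
\]
Substituting the conclusion of Lemma \ref{lemmaregular} into \eqref{differenced} completes the proof.
\end{proof}

\subsection{Phases of short reach}
The cancellation itself comes from the following consequence of Bourgain's discretized sum-product theorem \cite{Bourgain}.

\begin{theorem}[Special case of Proposition 3.2 of \cite{BD}]\label{theoremBD}
For every $\gamma>0$ there exist $k\in\N$ and $\kappa,C>0$ with the following property. Let $|\eta|\geq1$, and let $\nu_1,\ldots,\nu_k$ be measures on $[1,2]$, each of mass at most one, such that
\[
(\nu_i\times\nu_i)\{(x,x'):|x-x'|\leq\sigma\}\leq\sigma^\gamma\qquad\text{whenever }|\eta|^{-1}\leq\sigma\leq|\eta|^{-\kappa}.
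\]
Then
\[
\left|\int e(\eta x_1\cdots x_k)\,d\nu_1(x_1)\cdots d\nu_k(x_k)\right|\leq C|\eta|^{-\kappa}.
\]
\end{theorem}

Let $k$ and $\kappa$ correspond to $\gamma=\alpha/9$. The next proof follows the scheme of \cite{BD}, with the blocks of digits centered at good points.

\begin{lemma}\label{lemmashort}
There exists $c_1>0$ such that the following holds. Let $\Lambda\geq\varepsilon L$, let $p_0<\cdots<p_{k+2}$ be good points with gaps at least $20\Lambda$, and let $0\leq t\leq p_0$. Then
\[
\beta(t;[p_{k+1}+\Lambda,p_{k+1}+3\Lambda])\leq2^{-c_1\Lambda}.
\]
\end{lemma}
\begin{proof}
Let $\phi$ be a regular phase whose reach $\rho$ at $t$ lies in the given interval. Split a random word of $\WW(t,p_{k+1})$ as
\[
\omega=u_0w_1u_1\cdots w_ku_k,\qquad w_i\in\WW(p_i-5\Lambda,p_i+5\Lambda).
\]
It suffices to prove the bound with the $u_i$ fixed. Each set $g_{u_i}(\DD)$ has diameter $\lesssim2^{-10\Lambda}$. If $x,x'$ are independent copies of $x_{p_{k+1}}$, then the Cauchy--Schwarz inequality gives
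\begin{equation}\label{squared}
|\EE\,e(\phi(g_\omega(x)))|^2\leq\EE_{x,x'}\big|\EE_\omega\,e\big(\phi(g_\omega(x))-\phi(g_\omega(x'))\big)\big|.
\end{equation}
By Lemma \ref{lemmagood}(b), the pairs with $|x-x'|\leq2^{-\Lambda/2}$ contribute $\lesssim2^{-\alpha\Lambda/2}$. Fix any other pair, and put
\[
X_i=|g_{u_{i-1}w_i}'(g_{u_i}(0))|.
\]
These are independent random variables. By the mean value theorem, the difference $\phi(g_\omega(x))-\phi(g_\omega(x'))$ equals
\begin{equation}\label{product}
\pm\phi'(g_{u_0}(0))\,\big(g_{u_k}(x)-g_{u_k}(x')\big)\,X_1\cdots X_k
\end{equation}
up to a relative error $\lesssim2^{-10\Lambda}$, with a sign that does not depend on the $w_i$. The modulus of \eqref{product} is $\approx2^{\rho-p_{k+1}}|x-x'|$, so the absolute error is $\lesssim2^{-7\Lambda}$.

We next show that
\begin{equation}\label{nonconcentration}
\PP(|\log X_i-a|\leq2\sigma)\lesssim\sigma^{\alpha/8}\qquad(a\in\R,\ 2^{-4\Lambda}\leq\sigma\leq1).
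\end{equation}
Cut $w_i=w^-w^+$ at $p_i$, and let $y=y_{u_{i-1}w^-}$ and $z=g_{w^+u_i}(0)$. By \eqref{mobius} and the chain rule,
\[
\log X_i=A^-(w^-)+A^+(w^+)-2\log(1+yz)
\]
for some functions $A^\pm$. Take independent copies $\widetilde w^\pm$ of $w^\pm$, with corresponding values $\widetilde y$ and $\widetilde z$. By two applications of the Cauchy--Schwarz inequality, the fourth power of the probability in \eqref{nonconcentration} is at most the probability that all four words $w^-w^+$, $w^-\widetilde w^+$, $\widetilde w^-w^+$, $\widetilde w^-\widetilde w^+$ belong to the event. When they do,
\[
\left|\log\frac{(1+yz)(1+\widetilde y\widetilde z)}{(1+y\widetilde z)(1+\widetilde yz)}\right|\leq8\sigma.
\]
The numerator and denominator differ by $(y-\widetilde y)(z-\widetilde z)$, so one of these two factors is $O(\sigma^{1/2})$. By Lemma \ref{lemmagood}(b) this has probability $\lesssim\sigma^{\alpha/2}$, and \eqref{nonconcentration} follows.

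Now split the range of each $X_i$ into $O(L)$ intervals of the form $[2^j,2^{j+1})$, and rescale each of them to $[1,2)$. The expectation of $e(\cdot)$ evaluated at \eqref{product} becomes a sum of $O(L^k)$ integrals of the kind in Theorem \ref{theoremBD}, with $2^{\Lambda/3}\leq|\eta|\leq2^{4\Lambda}$. The relevant values of $\sigma$ lie between $2^{-4\Lambda}$ and $2^{-\kappa\Lambda/3}$, so \eqref{nonconcentration} verifies the hypothesis with $\gamma=\alpha/9$ when $M$ is large. The right-hand side of \eqref{squared} is therefore
\[
\lesssim2^{-\alpha\Lambda/2}+2^{-7\Lambda}+2^{-\kappa\Lambda/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{theorempartial}}\label{sectionpartial}

For a set of indices $B$, let $\EE_B$ denote the average over $(a_n)_{n\in B}\in\prod_{n\in B}D_n$. The full statement of the theorem reads as follows.

\begin{theorem}\label{theorempartial}
There exists $\delta_0>0$, depending only on $\theta$, such that the following holds for every $\varepsilon>0$ and all sufficiently large $M$. Let $2^{P_{M-1}}<|\xi|\leq2^{P_M}$ and $z_*\in[0,1/2]$, and put
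\[
F(a_1,\ldots,a_M)=e(\xi g_{a_1\cdots a_M}(z_*)).
\]
If $\{1,\ldots,M\}=B\sqcup S\sqcup T$ and $|B|\geq\max(|T|,\varepsilon L)$, then for every choice of digits $a_n\in D_n$, $n\in T$,
\[
\EE_S|\EE_BF|^2\leq2^{-\delta_0|B|}.
\]
\end{theorem}

We first combine the two lemmas of the previous section.

\begin{proposition}\label{propositiondecay}
There exists $c>0$ such that the following holds. Let $p\in\GG$, and suppose that $d:=L-p\geq\varepsilon L$ and $|\GG\cap[p,L]|\geq d/5$. Let $\psi$ be a phase with $\psi'=Qh$, where $\deg Q\leq1$, $\|Q\|\approx2^d$, and $h$ is holomorphic with $1/2\leq|h|\leq2$ on $\DD$. Then
\[
|\EE\,e(\psi(x_p))|\leq2^{-cd}.
\]
\end{proposition}
\begin{proof}
Put
\[
\Lambda=\frac d{200(k+3)},\qquad W=\frac\Lambda K,\qquad H=\Big\lfloor\frac d{8000W}\Big\rfloor.
\]
The numbers $\Lambda/d$, $W/d$ and $H$ depend only on $\theta$. In particular the earlier lemmas are available, with a smaller value of $\varepsilon$. Since $W\leq d/10^5$, we have $H(R-2)W\geq d$.

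Choose $p^*$ with $|\GG\cap[p,p^*]|=d/10$. A compact set of measure at least $N\lambda$ contains $N$ points with gaps at least $\lambda$, as one sees by picking points greedily from the left. Hence there are good points $p_0<\cdots<p_{k+2}$ in $[p^*,L]$ with gaps at least $20\Lambda$. Likewise, since $d/10-401W\geq d/20$, there are good points
\[
p=t_0<t_1<\cdots<t_H\leq p^*-W
\]
with gaps at least $400W$. Let $a=p_{k+1}+\Lambda$, and for $0\leq i\leq H$ let
\[
\beta_i=\beta\big(t_i+W;[a,\,a+2\Lambda+(H-i)(R-2)W]\big).
\]
Define $c_2>0$ by $c_2d=\min(c_1\Lambda,\alpha W/(4K))$. Lemma \ref{lemmashort} gives $\beta_H\leq2^{-c_2d}$.

Let $1\leq i\leq H$, and consider a phase that occurs in the definition of $\beta_{i-1}$, with reach $\rho$. If $\rho\leq a+2\Lambda$, we apply Lemma \ref{lemmashort}. Otherwise $\rho-KW=\rho-\Lambda\geq a$, and we apply Lemma \ref{lemmadifferencing} at the good point $t_i$. Together the two cases give
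\[
\beta_{i-1}\leq(2^{-c_2d}+\beta_i)^{1/(2s)}.
\]
By downward induction, $\beta_0\leq2\cdot2^{-c_2d/(2s)^H}$.

Finally, Lemma \ref{lemmaregular} for polynomials of degree at most one gives
\[
|\EE\,e(\psi(x_p))|\leq2^{-\alpha W/3}+\beta(p+W;[L-2W,L+2W]).
\]
We have $L-2W\geq p_{k+2}-2W\geq a$ and $L+2W\leq a+2\Lambda+d$. So the last term is at most $\beta_0$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorempartial}]
By Lemma \ref{lemmagood}(a), $|\GG\cap B|\geq\frac{39}{40}|B|$. Choose $p'$ with
\[
|\GG\cap B\cap[p',L]|=|B|/2,
\]
and let $B'$ be the set of indices in $B$ whose intervals meet $\GG$ and lie in $[0,p']$. Then $|B'|\geq2|B|/5$ for large $M$. By Jensen's inequality,
\begin{equation}\label{pair}
\EE_S|\EE_BF|^2\leq\EE_{(S\cup B)\setminus B'}|\EE_{B'}F|^2=\EE\,e\big(\xi g_\omega(z_*)-\xi g_{\widetilde\omega}(z_*)\big),
\end{equation}
where $\omega,\widetilde\omega\in\WW(0,L)$ have independent digits at the indices in $B'$ and the same digits elsewhere. The event $\omega=\widetilde\omega$ has probability at most $2^{-\theta|B'|/2}\leq2^{-\theta|B|/5}$.

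If $\omega\neq\widetilde\omega$, let $n\in B'$ be the last index at which they differ, and pick $p\in\GG\cap(P_{n-1},P_n]$. Condition on $n$ and on the prefixes $w,\widetilde w\in\WW(0,p)$ of the two words. Their common suffix is then uniformly distributed in $\WW(p,L)$. The conditional expectation in \eqref{pair} is thus $\EE\,e(\psi(x_p))$, where
\[
\psi=\xi(g_w-g_{\widetilde w}).
\]
Let us check the hypotheses of Proposition \ref{propositiondecay}. We have $d=L-p\geq|B|/2\geq\varepsilon L/2$. The complement of $\GG$ in $[0,L]$ has measure at most $2|T|\leq2|B|$, so
\[
|\GG\cap[p,L]|\geq\max(|B|/2,\,d-2|B|)\geq d/5.
\]
Write $q,y$ and $\widetilde q,\widetilde y$ for the quantities in \eqref{mobius} attached to $w$ and $\widetilde w$, and let $y_0=(qy+\widetilde q\widetilde y)/(q+\widetilde q)$. Then $\psi'=Qh$, where
\[
Q(z)=\pm\frac{\xi(q+\widetilde q)}{q^2\widetilde q^{\,2}}\big((\widetilde q-q)+(\widetilde q\widetilde y-qy)z\big),\qquad h(z)=\frac{1+y_0z}{(1+yz)^2(1+\widetilde yz)^2}\cdot
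\]
Clearly $1/2\leq|h|\leq2$. The last letters of $w$ and $\widetilde w$ differ, so Lemma \ref{lemmawords}(b), applied to the single index $n$, gives $|y-\widetilde y|\gtrsim1$. The identity
\[
q(\widetilde y-y)=(\widetilde q\widetilde y-qy)-(\widetilde q-q)\widetilde y
\]
now shows that $\max(|\widetilde q-q|,|\widetilde q\widetilde y-qy|)\approx q$. Hence $\|Q\|\approx|\xi|q^{-2}\approx2^d$.

The proposition applies, and we conclude that
\[
\EE_S|\EE_BF|^2\leq2^{-\theta|B|/5}+2^{-c|B|/2}.
\]
The theorem follows with $\delta_0=\min(\theta/6,c/3)$.
\end{proof}

\section{Proof of Theorem \ref{theoremsalem}}\label{sectionsalem}

We now turn to the main result.

\begin{theorem}\label{theoremsalem}
For every $0<\theta\leq1$ there exists $\delta_0>0$ with the following property. Let $D\subset\N$ be $\theta$-dense, let $0<\delta\leq\delta_0$, and let $E\subset\N$ be a possibly empty set with $\HD(J_E)<\delta$. Then there is a set $I$ with $E\subset I\subset E\cup D$ such that
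\[
\FD(J_I)=\HD(J_I)=\delta.
\]
Moreover, there is a probability measure $\mu$, carried by numbers whose digits increase strictly and lie in $I\cap D$, such that $\widehat\mu(\xi)=O_\varepsilon(|\xi|^{-\delta/2+\varepsilon})$ for every $\varepsilon>0$.
\end{theorem}

We take $\delta_0$ from Theorem \ref{theorempartial}. It does not depend on $n_0$, so we are free to increase $n_0$.

\subsection{Constructing $I$ and $\mu$}
For $A\subset\N$ let
\[
\Sigma(A)=\sum_{j\geq0}\sum_{w\in A^j}\max_{[0,1]}|g_w'|^\delta,
\]
where the empty word contributes $1$. By a theorem of R. D. Mauldin and M. Urba\'nski \cite[Theorem 3.15]{MU}, $\HD(J_E)$ is the infimum of those $t$ for which $\sum_{w\in E^j}\max_{[0,1]}|g_w'|^t$ decays exponentially in $j$. Consequently $\Sigma(E)<\infty$. (If $\#E\leq1$, this is immediate.) Put
\[
N_n=\lceil2^{2\delta\ell_n}/\ell_n^2\rceil,
\]
and take $n_0$ so large that
\begin{equation}\label{small}
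\sum_{n\geq1}N_n2^{-2\delta\ell_n}\leq\sum_{\ell>n_0}(\ell^{-2}+2^{-2\delta\ell})<\frac1{\Sigma(E)}\cdot
\end{equation}
Let $Y_{n,i}$, for $n\geq1$ and $1\leq i\leq N_n$, be independent random variables, with $Y_{n,i}$ uniform in $D_n$. Define
\[
I=E\cup\{Y_{n,i}:n\geq1,\ 1\leq i\leq N_n\}.
\]
Let $\mu_n$ be the empirical measure of the sample $Y_{n,1},\ldots,Y_{n,N_n}$, and let $\mu$ be the image of $\prod_n\mu_n$ under the map $(a_n)\mapsto[0;a_1,a_2,\ldots]$. It is carried by numbers whose digits increase strictly and lie in $I\cap D$.

\begin{lemma}\label{lemmahausdorff}
For every outcome, $\HD(J_I)\leq\delta$.
\end{lemma}
\begin{proof}
Cut each word over $I$ at its letters from $I\setminus E$. The chain rule and \eqref{small} give
\[
\Sigma(I)\leq\sum_{j\geq0}\Sigma(E)^{j+1}\Big(\sum_{a\in I\setminus E}a^{-2\delta}\Big)^j<\infty.
\]
For each $j$ the intervals $g_w([0,1])$, $w\in I^j$, cover $J_I$. The sum of the $\delta$th powers of their lengths tends to zero as $j\to\infty$.
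\end{proof}

\subsection{A moment inequality}
We use Rosenthal's inequality in Hilbert space \cite[Theorem 4.1]{Pinelis}, in the following form. For $m\geq2$ there exists $C_m\geq1$ such that, if $V_1,\ldots,V_N$ are independent copies of a bounded random vector $V$ in a Hilbert space with norm $|\cdot|$, then
\begin{equation}\label{rosenthal}
\Big\|\frac1N\sum_{i=1}^NV_i\Big\|_m\leq C_m\big(|\EE V|+N^{-1/2}\|V\|_2+N^{-1+1/m}\|V\|_m\big).
\end{equation}
Here $\|V\|_m=(\EE|V|^m)^{1/m}$. Iterating \eqref{rosenthal} gives a variant of the moment inequalities of E. Gin\'e, R. Lata{\l}a, and J. Zinn \cite{GLZ}. We give the proof because the dependence on $M$ matters.

\begin{lemma}\label{lemmamoment}
Let $F$ be a function on $D_1\times\cdots\times D_M$ with values in a Hilbert space, and let $U_M(F)=\int F\,d\mu_1\cdots d\mu_M$. Then
\[
\|U_M(F)\|_m\leq C_m^M\sum_{B,S,T}\ \prod_{n\in S}N_n^{-1/2}\prod_{n\in T}N_n^{-1+1/m}\max_{(a_n)_{n\in T}}\big(\EE_S|\EE_BF|^2\big)^{1/2},
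\]
where the sum is over all partitions $\{1,\ldots,M\}=B\sqcup S\sqcup T$.
\end{lemma}
\begin{proof}
We use induction on $M$, the case $M=0$ being trivial. Let $\mathcal H$ be the Hilbert space. For $a\in D_M$ let $F_a=F(\,\cdot\,,a)$, and regard $\widetilde F=(F_a)_{a\in D_M}$ as a function of $M-1$ variables with values in $L^2(D_M;\mathcal H)$, where $D_M$ carries the uniform probability measure.

Apply \eqref{rosenthal} to the $M$th sample, with the other samples held fixed. Then take the $L^m$ norm over the other samples. This bounds $\|U_M(F)\|_m$ by $C_m$ times
\[
\|U_{M-1}(\EE_aF_a)\|_m+N_M^{-1/2}\|U_{M-1}(\widetilde F)\|_m+N_M^{-1+1/m}\max_a\|U_{M-1}(F_a)\|_m.
\]
Apply the induction hypothesis to each of the three terms. They produce the partitions with $M\in B$, $M\in S$ and $M\in T$, respectively.
\end{proof}

\subsection{Estimating $\widehat\mu$}
Fix $0<\varepsilon<1$ and let $m=\lceil4/\varepsilon\rceil$. Given a large $\xi>0$, choose $M$ with $2^{P_{M-1}}<\xi\leq2^{P_M}$, and let $L=P_M$. Then $\widehat\mu(\xi)$ is an average of the quantities $U_M(F)$, where
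\[
F(a_1,\ldots,a_M)=e(-\xi g_{a_1\cdots a_M}(z_*)),
\]
over the tails $z_*=[0;a_{M+1},a_{M+2},\ldots]\in[0,1/2]$. The distribution of the tail is independent of the first $M$ samples. Therefore
\[
\|\widehat\mu(\xi)\|_m\leq\sup_{z_*\in[0,1/2]}\|U_M(F)\|_m.
\]

Consider one partition in Lemma \ref{lemmamoment}. We have $\prod_{n\leq M}\ell_n^2=2^{o(L)}$ and $|B|+|S|+|T|=L$, so
\begin{align*}
\prod_{n\in S}N_n^{-1/2}\prod_{n\in T}N_n^{-1+1/m}
&\leq2^{-\delta|S|/2-\delta(1-1/m)|T|+o(L)}\\
&\leq2^{-\delta L/2+\varepsilon L}\cdot2^{\delta(|B|-|T|)/2}
\end{align*}
for large $\xi$. We claim that
\[
2^{\delta(|B|-|T|)/2}\big(\EE_S|\EE_BF|^2\big)^{1/2}\leq2^{\varepsilon L}.
\]
If $|B|<\max(|T|,\varepsilon L)$, this holds because $|F|=1$. Otherwise it follows from Theorem \ref{theorempartial}, since $\delta\leq\delta_0$. There are $3^M$ partitions, and $(3C_m)^M=2^{o(L)}$. Hence for all large $\xi$,
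\[
\|\widehat\mu(\xi)\|_m\leq\xi^{-\delta/2+3\varepsilon},
\]
and Markov's inequality gives
\[
\PP\big(|\widehat\mu(\xi)|>\xi^{-\delta/2+4\varepsilon}\big)\leq\xi^{-\varepsilon m}\leq\xi^{-4}.
\]

These probabilities are summable along the sequence $\xi=\sqrt j$, $j\in\N$. By the Borel--Cantelli lemma, almost surely only finitely many of the corresponding events occur. Every $\xi\geq1$ is within $1/\xi$ of a term of this sequence, $\widehat\mu$ is $2\pi$-Lipschitz, and $|\widehat\mu(-\xi)|=|\widehat\mu(\xi)|$. So almost surely
\[
\widehat\mu(\xi)=O(|\xi|^{-\delta/2+4\varepsilon})\qquad\text{as }|\xi|\to\infty.
\]
Letting $\varepsilon$ tend to zero along a sequence, we see that almost surely this holds for every $\varepsilon>0$. For any such outcome, Lemma \ref{lemmahausdorff} yields
\[
\delta\leq\FD(J_I)\leq\HD(J_I)\leq\delta,
\]
and Theorem \ref{theoremsalem} is proved. \qed

\end{document}
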